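\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\title{\bf A Wiener criterion and nonuniqueness\\ for nonlocal fully nonlinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the bounded open sets in which the Dirichlet problem has a viscosity solution for every uniformly elliptic nonlocal operator, translation invariant or not, and every bounded continuous exterior datum. Ellipticity is meant in the sense of Schwab and Silvestre. The necessary and sufficient condition is the divergence of a family of Wiener integrals of Hausdorff contents, and it does not depend on the order of the equation. We also show that the solution need not be unique, even for a linear equation in a ball with a uniformly continuous coefficient.
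\end{abstract}

\section{Introduction}

We study the solvability, in the viscosity sense, of the Dirichlet problem
\begin{equation}\label{eq:D}
\begin{cases}
I(x,u(x),u(\cdot))=0&\text{in }\Omega,\\
u=g&\text{in }\Omega^c.
\end{cases}
\end{equation}
Here $\Omega\subset\R^n$ is an arbitrary bounded open set, $g$ is bounded and continuous, and $I$ is a uniformly elliptic nonlocal operator of order $\sigma\in(0,2)$ whose dependence on $x$ is merely continuous.

The model case is the Bellman--Isaacs equation
\begin{equation}\label{eq:BI}
\sup_\alpha\inf_\beta\Big\{-\int_{\R^n}\delta_zu(x)K_{\alpha\beta}(x,z)\,dz+b_{\alpha\beta}(x)\cdot\nabla u(x)+c_{\alpha\beta}(x)u(x)+f_{\alpha\beta}(x)\Big\}=0,
\end{equation}
where $\delta_zu(x)$ is the increment $u(x+z)-u(x)$, compensated if $\sigma\ge1$. The kernels belong to the class of R. Schwab and L. Silvestre \cite{SS}. They are bounded above by a multiple of $|z|^{-n-\sigma}$ on average over annuli, and bounded below by such a multiple on a symmetric set occupying a proportion $\mu$ of each annulus.

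When a comparison principle is available, \eqref{eq:D} can be solved by Perron's method. We refer to G. Barles, E. Chasseigne and C. Imbert \cite{BCI}, to L. Caffarelli and L. Silvestre \cite{CS}, and to the book of X. Fern\'andez-Real and X. Ros-Oton \cite{FR}, which treats translation invariant operators in Lipschitz domains. For some equations depending on $x$, solutions were constructed by D. Kriventsov \cite{Kr} and J. Serra \cite{Se}. The closest result to ours is due to C. Mou, who proved in \cite[Theorem 5.6]{Mou} that \eqref{eq:D} is solvable for every uniformly elliptic $I$ if $\Omega$ satisfies a uniform exterior ball condition. In \cite[Remark 5.3]{Mou} he asked whether this condition is needed, and suggested the cone condition as a replacement. Uniqueness for equations depending on $x$ is listed as open in \cite{KRS,SS}. Partial results were obtained by C. Mou and A. \'Swi\k{e}ch \cite{MS} and, for the martingale problem, by R. Bass and H. Tang \cite{BT}.

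In rough domains, Y. Lian, K. Zhang, D. Li and G. Hong \cite{LZLH} proved boundary H\"older estimates for the fractional Laplacian when $\Omega^c$ has positive lower Lebesgue density. M. Kim, K.-A. Lee and S.-C. Lee \cite{KLL} established the Wiener criterion for nonlocal equations in divergence form, where a variational capacity is at hand. For second order fully nonlinear equations see \cite{LL}. We know of no earlier characterization of the domains for nonlocal equations in nondivergence form.

Our main result, Theorem \ref{thm:main}, states that \emph{problem \eqref{eq:D} has a viscosity solution for all uniformly elliptic $I$ of order $\sigma$ and all $g$ if and only if every $x_0\in\partial\Omega$ satisfies}
\begin{equation}\label{eq:W}\tag{W}
\int_0^1\left(\frac{\cH^d_\infty(B_r(x_0)\setminus\Omega)}{r^d}\right)^{p}\frac{dr}{r}=\infty
\qquad\text{for all }0<d<n\text{ and }1\le p<\infty,
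\end{equation}
where $\cH^d_\infty$ is the Hausdorff content. The assumptions on $I$ are those of \cite[Theorem 5.6]{Mou}. Condition \eqref{eq:W} holds under the cone condition, at every point where $\Omega^c$ has positive upper density, at certain cusps, and in some cases where $\Omega^c$ is Lebesgue null near $x_0$.

In Section 3 we apply Perron's method to a sequence of obstacle problems, for which no boundary barriers are needed. We use the bump construction of H. Ishii \cite{Is}, together with the idea from \cite{Mou} of taking the supremum over continuous subsolutions only and applying the weak Harnack inequality to each of them.

In Section 4 we show that the weak Harnack inequality of \cite{SS} remains true with Lebesgue measure replaced by $\cH_\infty^{d_0}$, for some $d_0<n$. The proof is a hole filling argument. It yields a weak relative of the $W^{2,\epsilon}$ and $W^{\sigma,\epsilon}$ estimates of F.-H. Lin \cite{Lin} and H. Yu \cite{Yu}. We deduce a boundary modulus of continuity and an existence result in every bounded open set, Theorem \ref{thm:ex}. For a given operator only one pair $(d,p)$ in \eqref{eq:W} is needed.

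In Section 5 we prove that \eqref{eq:W} is necessary. We construct supersolutions comparable to the nonlinear potentials of L. I. Hedberg and T. Wolff \cite{HW} by adding up solutions of Monge--Amp\`ere equations over a lacunary sequence of scales. Where \eqref{eq:W} fails, this gives a linear equation with symmetric kernels and no solution. Any $\mu<1$ may be prescribed in this construction. We do not claim necessity for the smaller class with $\mu=1$, and we do not determine the best pair $(d,p)$ for fixed ellipticity constants.

In Section 6 we show that uniqueness cannot be added to the conclusion. It fails for a linear equation with kernel $a(x,z)|z|^{-n-\sigma}$, where $a$ is uniformly continuous and as close to $1$ as we wish; see Theorem \ref{thm:non}. The example is modelled on the use of infinitely many scales in N. Nadirashvili's example \cite{N} for second order equations with measurable coefficients, and it uses the perturbed test functions of L. C. Evans \cite{E}. Another departure from the second order theory, the failure of integral ABP estimates, was found recently by Y. Jiang and L. Xu \cite{JX}.

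\section{Notation and definitions}

Throughout, $n\ge1$, $0<\sigma<2$, and $\Omega$ is a nonempty bounded open set. Balls $B_r(x)$ are open, $B_r=B_r(0)$ and $R_r=B_{2r}\setminus B_r$. The supremum norm is $\|\cdot\|$, and $C^2_b$ is the set of bounded $C^2$ functions on $\R^n$. A number is \emph{dyadic} if it is an integer power of $2$. For $0<d<n$ and $p\ge1$ we put
\[
\cH^d_\infty(E)=\inf\Big\{\sum_it_i^d:\ E\subset\bigcup_iB_{t_i}(y_i)\Big\},
\]
\[
h_d(x,r)=\frac{\cH^d_\infty(B_r(x)\setminus\Omega)}{r^d},\qquad \cW_{d,p}(x)=\int_0^1h_d(x,r)^p\,\frac{dr}r .
\]
Directly from the definition,
\begin{equation}\label{eq:h}
\frac{|B_r(x)\setminus\Omega|}{|B_r|}\le h_d(x,r)\le1,\qquad h_d(x,r)\le(r'/r)^d\,h_d(x,r')\quad\text{for }r\le r'.
\end{equation}
Hence $\cW_{d,p}(x)<\infty$ implies that $\sum_{j\ge 1}h_d(x,2^{-j})^p<\infty$ and that $h_d(x,r)\to0$ as $r\to0$.

Given $\lambda,\Lambda>0$ and $0<\mu\le1$, let $\cL$ be the class of measurable kernels $K\ge0$ such that, for every $r>0$:
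\begin{itemize}
\item[(H1)] $\int_{R_r}K\,dz\le(2-\sigma)\Lambda r^{-\sigma}$;
\item[(H2)] $\big|\int_{R_r}zK\,dz\big|\le\Lambda|1-\sigma|r^{1-\sigma}$;
\item[(H3)] $K\ge(2-\sigma)\lambda r^{-n-\sigma}$ on some set $A=-A\subset R_r$ with $|A|\ge\mu|R_r|$.
\end{itemize}
Let $\delta_z\varphi(x)=\varphi(x+z)-\varphi(x)-\chi^\sigma(z)\nabla\varphi(x)\cdot z$, where $\chi^\sigma$ is $0$, $\one_{B_1}$ or $1$ according as $\sigma<1$, $\sigma=1$ or $\sigma>1$. Let $C_0\ge0$, with $C_0=0$ if $\sigma<1$, and set
\[
M^+\varphi(x)=\sup_{K\in\cL}\int\delta_z\varphi(x)K(z)\,dz,\qquad M^-\varphi=-M^+(-\varphi),\qquad P^\pm\varphi=M^\pm\varphi\pm C_0|\nabla\varphi| .
\]
A constant is \emph{universal} if it depends only on $n,\sigma,\lambda,\Lambda,\mu,C_0$.

\begin{definition}\label{def:adm}
A map $I:\Omega\times\R\times C^2_b\to\R$ is an \emph{admissible operator of order $\sigma$} if:
\begin{itemize}
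\item[(I1)] for each $\varphi\in C_b^2$, $I(x,r,\varphi)$ is continuous in $(x,r)$ and nondecreasing in $r$;
\item[(I2)] $F_0:=\sup_\Omega|I(\cdot,0,0)|<\infty$;
\item[(I3)] for some $\lambda,\Lambda,\mu,C_0$ as above and some nondecreasing modulus $\varpi$,
\[
P^-(\varphi-\psi)(x)-\varpi(|r-s|)\le I(x,r,\psi)-I(x,s,\varphi)\le P^+(\varphi-\psi)(x)+\varpi(|r-s|)
\]
for all $x\in\Omega$, $r,s\in\R$ and $\varphi,\psi\in C^2_b$.
\end{itemize}
\end{definition}

\begin{remark}
These are the hypotheses of \cite[Theorem 5.6]{Mou}, imposed only on globally $C^2$ test functions. The operator in \eqref{eq:BI} is admissible if $K_{\alpha\beta}(x,\cdot)\in\cL$, the other coefficients are uniformly bounded and equicontinuous, $c_{\alpha\beta}\ge0$, $b_{\alpha\beta}=0$ when $\sigma<1$, and the integral terms are equicontinuous in $x$ for each $u\in C^2_b$.
\end{remark}

\begin{definition}
Let $G\subset\Omega$ be open. A bounded upper semicontinuous function $u$ on $\R^n$ is a \emph{subsolution} in $G$ if $I(x,u(x),\varphi)\le0$ whenever $\varphi\in C^2_b$ and $u-\varphi$ has a global maximum at $x\in G$. \emph{Supersolutions} are bounded, lower semicontinuous, and defined symmetrically. A subsolution (supersolution) of \eqref{eq:D} is one in $\Omega$ with $u\le g$ ($u\ge g$) in $\Omega^c$. A \emph{viscosity solution} of \eqref{eq:D} is both. In particular it is continuous in $\R^n$.
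\end{definition}

For $u$ bounded and lower semicontinuous, the inequality $P^-u\le F$ in an open set is understood in the same way, through test functions touching $u$ globally from below. Here $F$ is always a nonnegative constant.

We record some consequences of (I3). Adding a constant to $\varphi$ does not change $I(x,r,\varphi)$, and classical subsolutions in $C^2_b$ are subsolutions. With $\zeta_{x_0}(x)=|x-x_0|^2/(1+|x-x_0|^2)$ we have
\begin{equation}\label{eq:zeta}
|I(x,r,\varphi+\tau\zeta_{x_0})-I(x,r,\varphi)|\le C|\tau| .
\end{equation}
If $|u|\le N$ and $F=F_0+\varpi(N)$, then
\begin{equation}\label{eq:ext}
\begin{aligned}
P^-u\le F\ \text{ in }G&\quad\text{if $u$ is a supersolution in $G$},\\
P^-(-u)\le F\ \text{ in }G&\quad\text{if $u$ is a subsolution in $G$}.
\end{aligned}
\end{equation}

Finally, fix a ball $B_R\supset\overline\Omega$ and $\eta\in C_c^\infty(B_{2R})$ with $0\le\eta\le1$ and $\eta=1$ in $B_R$. For $x\in\Omega$,
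\begin{equation}\label{eq:eta}
\delta_z\eta(x)\le0\ \text{ for all }z,\qquad \delta_z\eta(x)=-1\ \text{ for }|z|\ge3R .
\end{equation}
By (H3), $P^+\eta\le-c_\Omega$ in $\Omega$ for some $c_\Omega>0$.

\section{Perron's method}

Let $I$ be admissible and let $g$ be bounded and continuous. Put
\[
\Theta=\|g\|+(F_0+1)\eta/c_\Omega,\qquad N=\|\Theta\|,\qquad F=F_0+\varpi(N).
\]
By (I1)--(I3),
\begin{equation}\label{eq:Theta}
I(x,r,\Theta)\ge1,\qquad I(x,-r,-\Theta)\le-1\qquad\text{for }x\in\Omega,\ r\ge0 .
\end{equation}
For $j\ge1$ define
\[
g_j=\max\{g-j\dist(\cdot,\Omega^c),-\Theta\},\qquad\Omega_j=\{x:\ j\dist(x,\Omega^c)>2N\}.
\]
Then $g_j\le g$, with equality in $\Omega^c$, and $g_j=-\Theta$ in $\Omega_j$. Let $\cF_j$ be the set of continuous functions $v\ge g_j$ which equal $g$ in $\Omega^c$ and are subsolutions in the open set $\{v>g_j\}\subset\Omega$. We set
\[
w_j=\sup_{v\in\cF_j}v .
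\]

\begin{lemma}\label{lem:F}
The family $\cF_j$ contains $g_j$ and is closed under finite maxima. Every $v\in\cF_j$ satisfies $|v|\le N$ and is a subsolution in $\Omega_j$. Every continuous subsolution of \eqref{eq:D} lies below $w_j$.
\end{lemma}

\begin{proof}
Clearly $g_j\in\cF_j$. A test function touching the maximum of two functions from above at $x$ touches the one which is larger at $x$. This shows that $\cF_j$ is closed under maxima, and that it contains $\max\{v_0,g_j\}$ for every continuous subsolution $v_0$ of \eqref{eq:D}.

Let $v\in\cF_j$. If $v-\Theta$ were positive somewhere, it would attain its maximum at some $x\in\Omega$ with $v(x)>\|g\|\ge g_j(x)$. Then $I(x,v(x),\Theta)\le0$, contrary to \eqref{eq:Theta}. So $-\Theta\le v\le\Theta$. At a point of $\Omega_j$ where $v=g_j$, a test function touching $v$ from above also touches $-\Theta$, which is a subsolution by \eqref{eq:Theta}.
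\end{proof}

\begin{lemma}\label{lem:w}
The function $w_j$ is a supersolution in $\Omega$, and $w_j=g$ in $\Omega^c$.
\end{lemma}

\begin{proof}
Being a supremum of continuous functions, $w_j$ is lower semicontinuous. It clearly equals $g$ in $\Omega^c$. Suppose that $\varphi\in C^2_b$ touches $w_j$ from below at $x_0\in\Omega$ and that $I(x_0,\varphi(x_0),\varphi)<0$. By \eqref{eq:zeta} and (I1) we can choose small positive numbers $\tau$, $r$ and $s$, in this order, so that $\psi=\varphi-\tau\zeta_{x_0}+s$ is a classical subsolution in $B_r(x_0)\subset\Omega$ and $\psi<w_j$ outside $B_r(x_0)$.

The open sets $\{v>\psi\}$, $v\in\cF_j$, cover the compact set $\overline\Omega\setminus B_r(x_0)$. Since $\cF_j$ is closed under maxima, a single $v\in\cF_j$ satisfies $v>\psi$ there. The same inequality holds in $\Omega^c$, where $v=w_j$. Therefore $\max\{v,\psi\}\in\cF_j$. This is impossible because $\psi(x_0)>w_j(x_0)$.
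\end{proof}

\section{Interior and boundary estimates}

In this section $C$ and $c$ denote positive universal constants, unless stated otherwise.

\subsection{A weak Harnack inequality for Hausdorff content}

We start from the stationary case of \cite[Theorem 6.1]{SS}. It is stated for $r=1$ in \cite[Lemma 4.3]{Mou}. The other radii follow by scaling, which changes $C_0$ by at most a universal amount.

\begin{lemma}[Schwab--Silvestre]\label{lem:WH}
There is a universal $\epsilon\in(0,1)$ with the following property. If $0<r\le3$, $u\ge0$ in $\R^n$ and $P^-u\le F$ in $B_{2r}(x)$, then
\[
r^{-n}\int_{B_r(x)}u^\epsilon\le C\Big(\inf_{B_r(x)}u+Fr^\sigma\Big)^\epsilon .
\]
\end{lemma}

The next lemma takes care of the tails in all our iterations.

\begin{lemma}\label{lem:it}
Let $0<q<1$, $A\ge1$, $B\ge a_0\ge a_1\ge\dots\ge0$ and $0\le\gamma_k\le1$. Assume that
\[
\gamma_ka_k\le A\Big(\sum_{i=1}^kq^{k-i}(a_{i-1}-a_i)+Bq^k\Big)\qquad\text{for all }k\ge0 .
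\]
Then $a_l\le2B\exp\big(-\frac c2\sum_{k=0}^l\gamma_k\big)$ for all $l\ge0$, where $c=(1-\sqrt q)/A$.
\end{lemma}

\begin{proof}
Let $Q_{-1}=1$ and $Q_k=(1+c\gamma_k)Q_{k-1}$. Since $1+c\le q^{-1/2}$, we have $Q_{k-1}\le q^{-(k-i)/2}Q_{i-1}$ for $0\le i\le k$. Multiply the hypothesis by $cQ_{k-1}$ and sum over $k\le l$ to get
\[
\sum_{k=0}^l(Q_k-Q_{k-1})a_k\le\sum_{i=1}^lQ_{i-1}(a_{i-1}-a_i)+B .
\]
The left side equals $Q_la_l-a_0+\sum_{i=1}^lQ_{i-1}(a_{i-1}-a_i)$. Hence $Q_la_l\le2B$, and it remains to use $1+t\ge e^{t/2}$ for $0\le t\le1$.
\end{proof}

Given a bounded lower semicontinuous $u$, a constant $F\ge0$ and $0<\rho\le1$, we use the following notation. Let $q=8^{-\sigma}$ and, for $k\in\mathbb Z$,
\[
r_k=8^{-k}\rho,\qquad m_k(x)=\inf_{B_{r_k}(x)}u,\qquad e_k=m_k-m_{k-1}\ge0 .
\]
Each $m_k$ is upper semicontinuous, and $m_k\uparrow u$ pointwise. For $k\ge0$ let
\[
D_k(x)=\sum_{i=1}^kq^{k-i}e_i(x)+q^k\Big(m_0(x)-\inf_{\R^n}u+F\rho^\sigma\Big).
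\]

\begin{lemma}\label{lem:loc}
Let $k\ge0$, and assume that $P^-u\le F$ in an open set $G\subset B_{6r_k}(x)$. Then $v=(u-m_{k-1}(x))^+$ satisfies
\[
P^-v\le Cr_k^{-\sigma}D_k(x)\ \text{ in }G,\qquad\inf_{B_{r_k}(x)}v\le D_k(x).
\]
In particular, if $P^-u\le F$ in $B_{2r_k}(x)$, then
\begin{equation}\label{eq:loc}
r_k^{-n}\int_{B_{r_k}(x)}\big(u(y)-m_k(x)\big)^\epsilon dy\le CD_k(x)^\epsilon .
\end{equation}
\end{lemma}

\begin{proof}
Observe that $Fr_k^\sigma+\sum_{-\infty<i\le k}q^{k-i}e_i(x)\le D_k(x)$. The infimum of $v$ in $B_{r_k}(x)$ is $e_k(x)$, so it is at most $D_k(x)$.

Fix a smooth function $0\le\chi_0\le1$ which is $0$ in $B_{7/8}$ and $1$ outside $B_1$, and put
\[
\chi(y)=\sum_{-\infty<i<k}e_i(x)\,\chi_0\big((y-x)/r_i\big).
\]
Then $\chi\in C^2_b$ and $\chi\ge(m_{k-1}(x)-u)^+$. Thus $v\le u-m_{k-1}(x)+\chi$, with equality in $B_{7r_k}(x)$. If $\varphi$ touches $v$ from below at $y\in G$, it follows that $u-(\varphi-\chi)$ has a global minimum at $y$. The $i$th term of $\chi$ vanishes in $B_{r_i/8}(y)$. So, by (H1),
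\[
P^-\varphi(y)\le F+M^+\chi(y)\le F+C\sum_{i<k}e_i(x)r_i^{-\sigma}\le Cr_k^{-\sigma}D_k(x).
\]
Applying Lemma \ref{lem:WH} to $v$ gives \eqref{eq:loc}.
\end{proof}

\begin{theorem}\label{thm:WH}
There is a universal $d_0\in(0,n)$ with the following property. If $0<\rho\le1$, $u\ge0$ in $\R^n$ and $P^-u\le F$ in $B_{6\rho}(x_0)$, then for all $t>0$
\[
\cH^{d_0}_\infty\big(\{u\ge t\}\cap B_\rho(x_0)\big)\le C\rho^{d_0}\,t^{-\epsilon}\Big(\inf_{B_\rho(x_0)}u+F\rho^\sigma\Big)^\epsilon .
\]
\end{theorem}

\begin{proof}
Let $x_0=0$. By homogeneity it suffices to prove the bound $C\rho^{d_0}t^{-\epsilon}$ when $\inf_{B_\rho}u+F\rho^\sigma\le1$. Lemma \ref{lem:WH} then gives $\int_{B_{3\rho}}u^\epsilon\le C\rho^n$, and therefore $0\le m_0\le m_1\le C$ in $B_{2\rho}$. For $k\ge0$ put
\[
f_k=u-m_k\ge0,\qquad G_k=B_{\rho+r_k},\qquad a_k=\rho^{-n}\int_{G_k}f_k^\epsilon .
\]
The sequence $a_k$ is nonincreasing and $a_0\le C$. We first show that it decays geometrically.

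If $|x-y|<r_{k+1}$, then $f_{k+1}(y)\le u(y)-m_k(x)$. Also $B_{r_{k+1}}(y)\subset G_k$ for $y\in G_{k+1}$. Integrating \eqref{eq:loc} over $x\in G_k$ and writing $q_1=q^\epsilon$, we obtain
\begin{equation}\label{eq:ak}
a_{k+1}\le C\rho^{-n}\int_{G_k}D_k^\epsilon\le C\sum_{i=1}^kq_1^{k-i}\rho^{-n}\int_{G_i}e_i^\epsilon+Cq_1^k .
\end{equation}
Since $f_{i-1}=f_i+e_i$, for every $\vartheta>0$ we have
\[
e_i^\epsilon\le\vartheta f_i^\epsilon+C_\vartheta(f_{i-1}^\epsilon-f_i^\epsilon).
\]
Indeed, where $e_i^\epsilon>\vartheta f_i^\epsilon$ we have $f_i\le f_{i-1}/(1+\vartheta^{1/\epsilon})$, while always $e_i\le f_{i-1}$. Consequently $\rho^{-n}\int_{G_i}e_i^\epsilon\le\vartheta a_i+C_\vartheta(a_{i-1}-a_i)$. Writing $a_i=a_k+\sum_{l=i+1}^k(a_{l-1}-a_l)$, we also see that
\[
\sum_{i=1}^kq_1^{k-i}a_i\le\frac1{1-q_1}\Big(a_k+\sum_{l=1}^kq_1^{k-l}(a_{l-1}-a_l)\Big).
\]
For a small universal $\vartheta$, \eqref{eq:ak} thus becomes
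\[
2a_{k+1}\le a_k+C\sum_{i=1}^kq_1^{k-i}(a_{i-1}-a_i)+Cq_1^k .
\]
After subtracting $a_{k+1}$ from both sides we can apply Lemma \ref{lem:it} with $\gamma_k=1$. Hence $a_k\le C8^{-3\beta k}$ for some universal $\beta\in(0,1)$. We take $d_0=n-\beta$.

We may assume that $t\ge2\sup_{B_\rho}m_1$, since otherwise the bound follows from $\cH^{d_0}_\infty(B_\rho)\le\rho^{d_0}$. Let $t_k=c\,t\,8^{-\beta k/\epsilon}$, with $c$ so small that $\sum_{k\ge2}t_k<t/2$. Since $u=m_1+\sum_{k\ge2}e_k$, the set $\{u\ge t\}\cap B_\rho$ is covered by the sets $E_k=\{e_k>t_k\}\cap B_\rho$, $k\ge2$.

If $x\in E_k$ and $y\in B_{r_k}(x)$, then $y\in G_{k-2}$ and $B_{r_{k-1}}(x)\subset B_{r_{k-2}}(y)$, so that
\[
f_{k-2}(y)\ge m_k(x)-m_{k-1}(x)>t_k .
\]
A maximal disjoint family of balls $B_{r_k}(x)$ with $x\in E_k$ therefore has at most $C8^{nk}a_{k-2}t_k^{-\epsilon}\le Ct^{-\epsilon}8^{(n-2\beta)k}$ members. The doubled balls cover $E_k$. Thus $\cH^{d_0}_\infty(E_k)\le C\rho^{d_0}t^{-\epsilon}8^{-\beta k}$, and we sum over $k$.
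\end{proof}

\subsection{Existence}

We return to the notation of Section 3 and put $p_0=1/\epsilon$. Part (i) of the next lemma is essentially \cite[Theorem 4.5]{Mou}.

\begin{lemma}\label{lem:est}
There is a universal $\alpha>0$ such that the following holds for $0<\rho\le1$.
\begin{itemize}
\item[(i)] If $B_{2\rho}(x_0)\subset\Omega_j$ and $0<r\le\rho$, then $\osc_{B_r(x_0)}w_j\le C(N+F)(r/\rho)^\alpha$.
\item[(ii)] If $x_0\in\partial\Omega$ and $0<|x-x_0|<\rho$, then, with $\omega_\rho=\sup_{B_{6\rho}(x_0)}|g-g(x_0)|$,
\begin{equation}\label{eq:bdry}
|w_j(x)-g(x_0)|\le\omega_\rho+C(N+F)\exp\Big(-c\int_{|x-x_0|}^\rho h_{d_0}(x_0,r)^{p_0}\frac{dr}r\Big).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $M_k$ and $m_k$ be the supremum and infimum of $w_j$ in $B_{r_k}(x_0)$. Put $a_k=M_k-m_k$ and
\[
S_k=\sum_{i=1}^kq^{k-i}(a_{i-1}-a_i)+q^k(2N+F).
\]
By Lemma \ref{lem:w}, \eqref{eq:ext} and \eqref{eq:loc}, the mean of $(w_j-m_k)^\epsilon$ over $B_{r_k}(x_0)$ is at most $CS_k^\epsilon$.

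By Lemma \ref{lem:F}, \eqref{eq:loc} also applies to $-v$ for each $v\in\cF_j$. Its integrand is then at least $\big((\sup_{B_{r_k}(x_0)}v-w_j)^+\big)^\epsilon$. Since $\cF_j$ is closed under maxima, we can let $v$ vary so that $\sup_{B_{r_i}(x_0)}v\to M_i$ for all $0\le i\le k$. Hence the mean of $(M_k-w_j)^\epsilon$ is also at most $CS_k^\epsilon$. As $a_k^\epsilon\le(w_j-m_k)^\epsilon+(M_k-w_j)^\epsilon$ in $B_{r_k}(x_0)$, we get $a_k\le CS_k$, and Lemma \ref{lem:it} applies.

(ii) Let $(u_0,\ell)$ be either $(w_j,\,g(x_0)-\omega_\rho)$ or $(-v,\,-g(x_0)-\omega_\rho)$ with $v\in\cF_j$. Put $u=\min\{u_0,\ell\}$. Then $u=\ell$ in $B_{6\rho}(x_0)\setminus\Omega$ and $\osc_{\R^n}u\le2N$.

We claim that $P^-u\le F$ in the whole ball $B_{6\rho}(x_0)$. Let $\varphi$ touch $u$ from below at a point $y$ of this ball. If $u(y)=\ell$, then $\varphi$ has a global maximum at $y$, so $P^-\varphi(y)\le0$. If $u(y)<\ell$, then $\varphi$ touches $u_0$ at $y$. Moreover $y\in\Omega$, and in the second case $v(y)>g(y)\ge g_j(y)$. So the claim follows from \eqref{eq:ext}.

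Let $a_k=\ell-\inf_{B_{r_k}(x_0)}u\in[0,2N]$ and $\gamma_k=h_{d_0}(x_0,r_k)^{p_0}$. The function $(u-m_{k-1}(x_0))^+$ is at least $a_k$ in $B_{r_k}(x_0)\setminus\Omega$. By Lemma \ref{lem:loc} and Theorem \ref{thm:WH}, applied with radius $r_k$, we have $\gamma_ka_k\le CD_k(x_0)$. Lemma \ref{lem:it} gives
\[
\ell-u_0\le a_k\le C(N+F)\exp\Big(-c\sum_{i=0}^k\gamma_i\Big)\quad\text{in }B_{r_k}(x_0).
\]
Choose $k$ with $r_{k+1}\le|x-x_0|<r_k$. By \eqref{eq:h}, the integral in \eqref{eq:bdry} is at most $C\sum_{i=0}^k\gamma_i$. The first choice of $(u_0,\ell)$ now gives the lower bound for $w_j(x)$. The second gives the upper bound on taking the supremum over $v$.
\end{proof}

\begin{theorem}\label{thm:ex}
Let $\Omega$ be any bounded open set, let $I$ be admissible, and let $g$ be bounded and continuous. Put $S=\{x_0\in\partial\Omega:\cW_{d_0,p_0}(x_0)<\infty\}$.
\begin{itemize}
\item[(i)] We have $\cH^{d_0}_\infty(S)=0$. There are a subsolution $u^\sharp$ and a supersolution $u_\flat$ in $\Omega$ which coincide outside $S$ and equal $g$ in $\Omega^c\setminus S$. They are locally $\alpha$-H\"older continuous in $\Omega$, and they satisfy \eqref{eq:bdry} in place of $w_j$.
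\item[(ii)] If $S=\emptyset$, then \eqref{eq:D} has a viscosity solution lying above all its continuous subsolutions, and a viscosity solution lying below all its continuous supersolutions.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:est}(i), a subsequence of $w_j$ converges locally uniformly in $\Omega$. Along it, define
\[
u^\sharp(x)=\limsup_{j\to\infty,\ y\to x}w_j(y),\qquad u_\flat(x)=\liminf_{j\to\infty,\ y\to x}w_j(y).
\]
These functions agree and are locally $\alpha$-H\"older in $\Omega$, and they equal $g$ outside $\overline\Omega$. They inherit \eqref{eq:bdry}. If $x_0\in\partial\Omega\setminus S$, then letting $x\to x_0$ and $\rho\to0$ in \eqref{eq:bdry} shows that $u^\sharp(x_0)=u_\flat(x_0)=g(x_0)$.

Let $\varphi\in C^2_b$ touch $u^\sharp$ from above at $x_0\in\Omega$, and let $\tau>0$. Choose $v_j\in\cF_j$ with $v_j(x_0)\to u^\sharp(x_0)$. In $\Omega^c$ we have $v_j=g\le\varphi$. So for large $j$ the function $v_j-\varphi-\tau\zeta_{x_0}$ has a global maximum at some $x_j\in\Omega$. Since $v_j\le w_j$, the definition of $u^\sharp$ forces $x_j\to x_0$ and $v_j(x_j)\to u^\sharp(x_0)$. In particular $x_j\in\Omega_j$ for large $j$, and $I(x_j,v_j(x_j),\varphi+\tau\zeta_{x_0})\le0$. Letting $j\to\infty$ and $\tau\to0$, we see from (I1) and \eqref{eq:zeta} that $u^\sharp$ is a subsolution. The same argument with minima of $w_j-\varphi+\tau\zeta_{x_0}$ and Lemma \ref{lem:w} shows that $u_\flat$ is a supersolution.

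At each $x\in S$ we have $h_{d_0}(x,r)\to0$. So $S$ is a countable union of sets $E$ with the following property: for some $\delta>0$, $E$ lies in a ball of radius $\delta$, and $h_{d_0}(x,r)\le2^{-d_0-1}$ for $x\in E$ and $r\le2\delta$. To compute $\cH_\infty^{d_0}(E)$ it suffices to use balls which meet $E$ and have radii $t_i\le\delta$. Each of them lies in a ball $B_{2t_i}(x_i)$ with $x_i\in E$. Since $E\subset\Omega^c$, we get $\cH^{d_0}_\infty(E)\le\frac12\sum t_i^{d_0}$ for every such cover. Hence $\cH^{d_0}_\infty(E)=0$, and (i) is proved.

If $S=\emptyset$, then $u^\sharp=u_\flat$ is a viscosity solution, and it lies above all continuous subsolutions by Lemma \ref{lem:F}. For the other solution, apply this to the admissible operator $-I(x,-r,-\varphi)$ and the datum $-g$.
\end{proof}

\begin{remark}
If $\inf_{r\le1}h_{d_0}(x_0,r)>0$ and $g$ is H\"older continuous at $x_0$, then so is the solution. It suffices to take $\rho=|x-x_0|^{1/2}$ in \eqref{eq:bdry}.
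\end{remark}

\section{Singular supersolutions and the Wiener criterion}

From now on all kernels are symmetric. For a bounded even measurable function $a\ge0$ we write
\[
\Delta_zu(x)=u(x+z)+u(x-z)-2u(x),\qquad L_au(x)=\frac12\int_{\R^n}\Delta_zu(x)\frac{a(z)}{|z|^{n+\sigma}}\,dz .
\]
If $u$ is bounded, and semiconcave near $x$, then $L_au(x)$ is well defined in $[-\infty,\infty)$.

\subsection{Construction of the supersolutions}

Our building block is a semiconcave bump which is strongly concave wherever a given measure concentrates.

\begin{lemma}\label{lem:MA}
Let $\omega$ be a Borel measure on $B_1$ of mass at most $1$. There is $\Psi\in C_c(B_2)$ such that, with positive constants depending only on $n$:
\begin{itemize}
\item[(i)] $0\le\Psi\le C$, $\Psi\ge1$ in $B_1$, and $\Delta_z\Psi(x)\le C|z|^2$ for all $x,z\in\R^n$;
\item[(ii)] for $|x|\le\frac12$ and $0<s\le\frac14$ there is a unit vector $\mathbf e$ such that
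\[
\Delta_z\Psi(x)\le-c\,s\,\omega(B_s(x))^{1/n}\qquad\text{whenever }|z|\le\tfrac12\text{ and }|z\cdot\mathbf e|\ge2s .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By the solvability of the Dirichlet problem for the Monge--Amp\`ere equation \cite[Theorem 1.6.2]{G}, there is a convex $\phi\in C(\overline B_3)$, vanishing on $\partial B_3$, with $|\partial\phi(E)|=\omega(E\cap B_1)$ for all Borel sets $E\subset B_3$. Aleksandrov's maximum principle \cite[Theorem 1.4.2]{G} gives $-C\le\phi\le0$. Hence $|\nabla\phi|\le C$ a.e. in $B_2$. Let $\Psi=\chi(1-\phi)$, where $0\le\chi\in C_c^\infty(B_2)$ equals $1$ in $\overline B_1$. Since $\chi D^2\phi\ge0$, we have $D^2\Psi\le C$ in the sense of distributions. This proves (i).

For (ii), put $f(z)=\Delta_z\phi(x)$. This function is even, convex and nonnegative in $B_2$, and $\Delta_z\Psi(x)=-f(z)$ for $|z|\le\frac12$. Let $t=f(z_0)$ be its maximum over $\overline B_{2s}$. If $\ell$ is a supporting affine function of $\phi$ at $x$, then $0\le\phi-\ell\le t$ in $B_{2s}(x)$. So the subgradients of $\phi-\ell$ in $B_s(x)$ have length at most $t/s$, and
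\[
\omega(B_s(x))\le|B_1|(t/s)^n .
\]
If $t=0$, any $\mathbf e$ will do. Otherwise $f$ has a nonzero subgradient at $z_0$, because $f(0)=0$. Let $\mathbf e$ be its direction. Then $f(z)\ge t$ when $z\cdot\mathbf e\ge2s$, and also when $z\cdot\mathbf e\le-2s$ since $f$ is even.
\end{proof}

Fix $0<d<n$, put $\kappa=n-d$, and let $p\ge\max\{1,4/\kappa\}$. For a finite Borel measure $\nu$ on $\R^n$, with total mass $|\nu|$, define
\[
\theta(x,r)=r^{-n}\int e^{-|x-y|/r}\,d\nu(y),\qquad W(x)=\sum_{l=0}^\infty\big(2^{-l\kappa}\theta(x,2^{-l})\big)^p .
\]
The function $W$ is a smoothed Wolff potential. We shall use the following facts, where $T_0=2(n+1)$:
\begin{align}
&\theta(x',r)\le e^{|x-x'|/r}\theta(x,r),\qquad\theta(x,r')\le(r/r')^n\theta(x,r)\quad\text{if }r'\le r,\label{eq:t1}\\
&\int e^{-|z|/r}\theta(x+z,r')\,dz\le C(n)\,r^n\theta(x,r)\quad\text{if }r'\le r/2,\label{eq:t2}\\
&\nu(B_{T_0r}(x))\ge\tfrac12r^n\theta(x,r)\quad\text{if }\theta(x,2r)\le\theta(x,r).\label{eq:t3}
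\end{align}
The inequalities \eqref{eq:t1} are immediate. For \eqref{eq:t2}, use Fubini's theorem and
\[
\frac{|z|}r+\frac{|x+z-y|}{r'}\ge\frac{|x-y|}r+\frac{|x+z-y|}{2r'} .
\]
For \eqref{eq:t3}, note that the complement of $B_{T_0r}(x)$ contributes at most $e^{-T_0/2}2^n\theta(x,2r)\le\frac12\theta(x,r)$ to $\theta(x,r)$.

\begin{lemma}\label{lem:U}
Let $0<\vartheta\le\frac14$. There is a constant $C_*$, depending only on $n,\sigma,d,p,\vartheta$, with the following property. For every $\nu$ there is a lower semicontinuous $U:\R^n\to[0,\infty]$, finite and locally semiconcave outside $\supp\nu$, such that:
\begin{itemize}
\item[(i)] $C_*^{-1}W\le U\le C_*W$;
\item[(ii)] $\liminf_{y\to x,\,y\ne x}U(y)\le C_*W(x)$ for every $x\in\R^n$;
\item[(iii)] for each $x\notin\supp\nu$ there is an even measurable function $0\le a\le C_*$, with $|\{a<1\}\cap R_r|\le\vartheta|R_r|$ for all $r>0$, such that
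\[
\int_{|z|\ge s}\Delta_zU(x)\frac{a(z)}{|z|^{n+\sigma}}\,dz\le C_*|\nu|^p\qquad\text{for every dyadic }s .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $\nu\neq0$. Fix a dyadic $T=T(n)\ge T_0$ such that a slab $\{|z\cdot\mathbf e|<2T_0\}$, $|\mathbf e|=1$, contains at most a quarter of the measure of $R_T$. Let $b\ge2$ be a dyadic number, to be fixed in Step 3. Until then, $C$ and $c$ depend only on $n,\sigma,d,p,\vartheta$, while $C_b$ may depend also on $b$. For $k\ge0$ put
\[
\rho_k=b^{-k},\qquad W_k(x)=\big(\rho_k^\kappa\,\theta(x,\rho_k)\big)^p .
\]
By \eqref{eq:t1}, $\sum_kW_k\le W\le C_b\sum_kW_k$.

\medskip\noindent\emph{Step 1: definition of $U$.}
Every point is within distance $\rho_k/2$ of the lattice $Z_k=n^{-1/2}\rho_k\mathbb Z^n$. For $\xi\in Z_k$, the measure
\[
\omega_{k,\xi}(E)=\frac{\nu(\xi+\rho_kE)}{3\rho_k^n\,\theta(\xi,\rho_k)},\qquad E\subset B_1,
\]
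has mass at most $1$. Let $\Psi_{k,\xi}$ be the function associated with it by Lemma \ref{lem:MA}, and set
\[
U_k(x)=\sum_{\xi\in Z_k}W_k(\xi)\,\Psi_{k,\xi}\Big(\frac{x-\xi}{\rho_k}\Big),\qquad U=\sum_{k=0}^\infty U_k .
\]
The supports of the terms of $U_k$ have bounded overlap. By Lemma \ref{lem:MA}(i) and \eqref{eq:t1},
\begin{equation}\label{eq:Uk}
cW_k\le U_k\le CW_k,\qquad\Delta_zU_k(x)\le C|z|^2\rho_k^{-2}W_k(x)\quad\text{for }|z|\le2T\rho_k .
\end{equation}
The last bound is obtained term by term, so it remains true if one term of $U_k$ is omitted. The first bounds give (i). Each $U_k$ is continuous, so $U$ is lower semicontinuous. At distance at least $\delta$ from $\supp\nu$ we have $W_k\le|\nu|^p\rho_k^{-dp}e^{-p\delta/\rho_k}$. Thus $\sum\rho_k^{-2}W_k$ converges uniformly there, and $U$ is locally semiconcave outside $\supp\nu$.

\medskip\noindent\emph{Step 2: an upper bound for most jumps.}
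Fix $x$ with $W(x)<\infty$, and abbreviate $\theta(r)=\theta(x,r)$ and $W_k=W_k(x)$. Let $r$ be dyadic. Since $\rho_i<r$ implies $\rho_i\le r/2$, we may use \eqref{eq:t2} and Chebyshev's inequality. They give a symmetric set $G_r\subset R_{Tr}$, with $|R_{Tr}\setminus G_r|\le2^{-n-1}\vartheta|R_{Tr}|$, on which
\[
\sum_{\rho_i<r}\rho_i^\kappa\,\theta(x\pm z,\rho_i)\le C\theta(r)\sum_{\rho_i<r}\rho_i^\kappa .
\]
The last sum is comparable to its first term. Taking $p$th powers, we get $\sum_{\rho_i<r}U_i(x\pm z)\le C\theta(r)^p\sum_{\rho_i<r}\rho_i^{\kappa p}$. Together with \eqref{eq:Uk}, this yields
\begin{equation}\label{eq:cost}
\Delta_zU(x)\le Cr^2\sum_{\rho_i\ge r}\rho_i^{-2}W_i+C\theta(r)^p\sum_{\rho_i<r}\rho_i^{\kappa p}\qquad\text{for }z\in G_r .
\end{equation}
In particular, by \eqref{eq:t1}, for $z\in G_r$,
\begin{equation}\label{eq:cost2}
\Delta_zU(x)\le\begin{cases}C|\nu|^p&\text{if }r>1,\\[2pt] C_b\,r^2\sum_{\rho_i\ge r}\rho_i^{-2}W_i&\text{if }r\le1.\end{cases}
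\end{equation}
For $r\le1$ and $z\in G_r$ it follows that $U(x+z)\le2U(x)+C_bW(x)$. This proves (ii).

\medskip\noindent\emph{Step 3: jumps which decrease $U$.}
Let $\tau=(\sigma+2)/2$ and
\[
X_i=\rho_i^{-\tau}W_i=\rho_i^{\kappa p-\tau}\theta(\rho_i)^p .
\]
Call $k\ge0$ a \emph{record} if $X_i\le X_k$ for all $i\le k$. We claim that, if $b$ is large enough, then for any two consecutive records $k<k'$ there are a dyadic $r\in[\rho_{k'},\rho_k)$ and a symmetric set $H_k\subset G_r$ with
\begin{equation}\label{eq:gain}
|H_k|\ge\tfrac12|R_{Tr}|,\qquad\Delta_zU(x)\le-r^2\rho_k^{-2}W_k\quad\text{for }z\in H_k .
\end{equation}

Put $A=b^{\kappa/2}$. Since $X_{k'}\ge X_k$ and $\kappa p-\tau\ge\kappa p/2$, we have $\theta(\rho_{k'})\ge A\theta(\rho_k)$. Let $r$ be the largest dyadic number in $[\rho_{k'},\rho_k]$ with $\theta(r)\ge A\theta(\rho_k)$. Then $r<\rho_k$ and $\theta(2r)\le\theta(r)$. By \eqref{eq:t1},
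\[
r\le A^{-1/n}\rho_k,\qquad\theta(r')\le2^nA\theta(\rho_k)\quad\text{for all dyadic }r'\in[r,\rho_k].
\]
We take $b$ so large that $2TA^{-1/n}\le\frac12$. Then $2Tr\le\rho_k/2$.

We estimate the right side of \eqref{eq:cost} for this $r$. Since $k$ is a record and $\tau<2$, the terms with $i\le k$ contribute at most
\[
Cr^2X_k\sum_{i\le k}\rho_i^{\tau-2}\le Cr^2\rho_k^{-2}W_k .
\]
Since $\kappa p\ge4$, the terms with $i>k$ in both sums contribute at most
\[
Cr^2A^p\theta(\rho_k)^p\sum_{i>k}\rho_i^{\kappa p-2}\le Cb^{2-\kappa p/2}r^2\rho_k^{-2}W_k\le Cr^2\rho_k^{-2}W_k .
\]

Now choose $\xi\in Z_k$ such that $\bar x=(x-\xi)/\rho_k$ has $|\bar x|\le\frac12$. Let $V$ be the term of $U_k$ with index $\xi$. By the remark after \eqref{eq:Uk}, the bound \eqref{eq:cost} holds also for $U-V$. Thus
\[
\Delta_z(U-V)(x)\le Cr^2\rho_k^{-2}W_k\qquad\text{for }z\in G_r .
\]
Let $s=T_0r/\rho_k\le\frac14$. By \eqref{eq:t3} and \eqref{eq:t1}, we have $\omega_{k,\xi}(B_s(\bar x))\ge cA(r/\rho_k)^n$ and $W_k(\xi)\ge cW_k$. Lemma \ref{lem:MA}(ii) provides a unit vector $\mathbf e$ such that
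\[
\Delta_zV(x)\le-cA^{1/n}r^2\rho_k^{-2}W_k\qquad\text{for }z\in R_{Tr}\text{ with }|z\cdot\mathbf e|\ge2T_0r .
\]
The constants in the last two displays do not depend on $b$. We fix $b$ so large that also $cA^{1/n}\ge C+1$. Then \eqref{eq:gain} holds with $H_k=G_r\cap\{|z\cdot\mathbf e|\ge2T_0r\}$.

\medskip\noindent\emph{Step 4: the kernel.}
Constants may now depend on $b$. Let $M=(np+1)/(\tau-\sigma)$. Call a record $k$ \emph{active} if the next record $k'$ exists and $k'-k\le M$. Let $G$ be the union of all the sets $G_r$, and let $H$ be the union of the sets $H_k$ over the active records. The sets $H_k$ lie in distinct annuli. We take
\[
a=\one_G+\Lambda_1\one_H
\]
with a large constant $\Lambda_1$. Each annulus $R_r$ is covered by two dyadic annuli, each of measure at most $2^n|R_r|$. Hence $|R_r\setminus G|\le\vartheta|R_r|$.

Let $s=Tr_0$ be dyadic. If $r_0>1$, the inequality in (iii) follows from \eqref{eq:cost2}. Otherwise choose $l$ with $\rho_{l+1}<r_0\le\rho_l$, and put $Y_i=\rho_i^{-\sigma}W_i=\rho_i^{\tau-\sigma}X_i$. Summing \eqref{eq:cost2} over dyadic $r\ge r_0$ and using $\sigma<2$, we get
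\begin{equation}\label{eq:G}
\int_{G\setminus B_s}\frac{\Delta_zU(x)}{|z|^{n+\sigma}}\,dz\le C|\nu|^p+C\sum_{i=0}^lY_i .
\end{equation}
Let $0=k_0<\dots<k_m$ be the records not exceeding $l$. Let $\Sigma$ be the sum of $Y_{k_j}$ over those $j<m$ for which $k_j$ is active. If $k_j$ is the last record not exceeding $i$, then $X_i\le X_{k_j}$. Since $\tau>\sigma$, this gives $\sum_{i\le l}Y_i\le C\sum_jY_{k_j}$. Moreover $X_{i+1}\le b^{np}X_i$ by \eqref{eq:t1}, so
\[
Y_{k_{j+1}}\le b^{\,np-(\tau-\sigma)(k_{j+1}-k_j)}\,Y_{k_j}.
\]
The factor here is at most $b^{np}$, and it is at most $\frac12$ if $k_j$ is not active. Hence $\sum_jY_{k_j}\le2Y_0+2b^{np}\Sigma$. As $Y_0\le|\nu|^p$, the right side of \eqref{eq:G} is at most $C|\nu|^p+C\Sigma$.

On the other hand, let $j<m$ and let $k_j$ be active. The corresponding radius in \eqref{eq:gain} satisfies $r\ge\rho_{k_{j+1}}\ge\max\{r_0,b^{-M}\rho_{k_j}\}$. In particular $H_{k_j}$ does not meet $B_s$. Since $\Delta_zU(x)\le0$ on all of $H$, we obtain
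\[
\int_{H\setminus B_s}\frac{\Delta_zU(x)}{|z|^{n+\sigma}}\,dz\le-c\Sigma .
\]
Taking $\Lambda_1=C/c$ proves (iii).
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm:nec}
Assume that \eqref{eq:W} fails at some $x_0\in\partial\Omega$, and let $0<\sigma<2$ and $0<\mu<1$. There are $g\in C_c^\infty(\R^n)$ and a bounded measurable $a:\Omega\times\R^n\to[0,\infty)$, smooth in $x$ and even in $z$, such that:
\begin{itemize}
\item[(i)] $|\{z\in R_r:a(x,z)\ge\frac12\}|\ge\mu|R_r|$ for all $x\in\Omega$ and $r>0$, and the linear operator $I(x,r,\varphi)=-L_{a(x,\cdot)}\varphi(x)$ is admissible;
\item[(ii)] no subsolution in $\Omega$ is both continuous in $\R^n$ and equal to $g$ in $\Omega^c$.
\end{itemize}
In particular \eqref{eq:D} has no viscosity solution.
\end{theorem}

\begin{proof}
Let $x_0=0$ and $\cW_{d,p}(0)<\infty$. Since $h_d\le1$, we may increase $p$ so that $p\ge4/(n-d)$. We shall use Lemma \ref{lem:U} with $\vartheta=(1-\mu)/4$. The constants below do not depend on the large integer $J$.

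\medskip\noindent\emph{Step 1: the measure.}
Put $\gamma_j=2^d(h_d(0,2^{-j})+2^{-j})$, so that $\sum_{j\ge1}\gamma_j^p<\infty$. The set $E_j=R_{2^{-j-1}}\setminus\Omega$ can be covered by balls $B_{t_{ji}}(y_{ji})$ with $y_{ji}\in E_j$ and $\sum_it_{ji}^d\le2^{-jd}\gamma_j$. Let $\nu$ be the sum of point masses of size $t_{ji}^d$ at $y_{ji}$, over all $j\ge J$ and all $i$. Then $\supp\nu\subset\Omega^c$, and $|\nu|\to0$ as $J\to\infty$.

If $y\in B_{t_{ji}}(y_{ji})$ with $j\ge J$, and $r\in[t_{ji},2t_{ji})$ is dyadic, then $r\le 1$ and $r^\kappa\theta(y,r)\ge2^{-d}e^{-1}$. Thus $W\ge c$ on $E=\bigcup_{j\ge J}E_j$. On the other hand, Young's inequality for sequences gives
\[
W(0)\le\sum_{l\ge0}\Big(\sum_{j\ge J}2^{(l-j)d}\exp(-2^{l-j-1})\,\gamma_j\Big)^p\le C\sum_{j\ge J}\gamma_j^p .
\]
Let $U$ be given by Lemma \ref{lem:U}. Choose $C_1$, independent of $J$, with $C_1U\ge1$ on $E$, and set
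\[
\widetilde U=\min\{C_1U,1\},\qquad\Phi=\widetilde U+\eta/4,\qquad\Gamma(y)=|y|^{-1/2}.
\]
The function $\Phi\ge0$ is bounded, lower semicontinuous, and locally semiconcave in $\Omega$. For large $J$, by Lemma \ref{lem:U}(ii),
\begin{equation}\label{eq:Phi}
\Phi\ge1\ \text{ in }B_{2^{-J}}\setminus(\Omega\cup\{0\}),\qquad\liminf_{y\to0,\ y\ne0}\Phi(y)\le\tfrac12 .
\end{equation}

\medskip\noindent\emph{Step 2: one kernel for $\Phi$ and $\Gamma$.}
Fix $x\in\Omega$, and let $a^0$ be given by Lemma \ref{lem:U}(iii). If $C_1U(x)<1$, then $\Delta_z\widetilde U(x)\le C_1\Delta_zU(x)$. Otherwise $\Delta_z\widetilde U(x)\le0$. So the inequality of Lemma \ref{lem:U}(iii) holds for $\widetilde U$ with constant $C_1C_*$, and by passing to the limit it holds also for $s=0$.

Let $s\in[3|x|,6|x|)$ be dyadic, and put $a_x=(1+\Lambda_2\one_{B_s^c})a^0$. By scaling and the local integrability of $\Gamma$, we have $L_{a^0}\Gamma(x)\le C|x|^{-1/2-\sigma}$. For $|z|\ge s$ we have $\Delta_z\Gamma(x)\le(\sqrt2-2)|x|^{-1/2}$, and $a^0\ge1$ on at least half of $R_s$. Hence $L_{a_x}\Gamma(x)<0$ for a suitable $\Lambda_2$ independent of $x$ and $J$. With this choice $L_{a_x}\widetilde U(x)\le C|\nu|^p$, while $L_{a_x}\eta(x)\le-c$ by \eqref{eq:eta}. We now fix $J$ so large that \eqref{eq:Phi} holds and
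\begin{equation}\label{eq:strict}
L_{a_x}\Phi(x)<0,\qquad L_{a_x}\Gamma(x)<0\qquad\text{for all }x\in\Omega .
\end{equation}

\medskip\noindent\emph{Step 3: smooth dependence on $x$.}
For fixed $x$, the functions $L_{a_x}\Phi$ and $L_{a_x}\Gamma$ are upper semicontinuous in $\Omega$. For the part of the integral with $|z|$ small, this follows from local semiconcavity and Fatou's lemma. The remaining part is continuous, because the convolution of a function in $L^1+L^\infty$ with one in $L^1\cap L^\infty$ is continuous. So both functions are negative in a neighbourhood $O_x\subset\Omega$ of $x$.

Take a smooth, locally finite partition of unity $\{\chi_i\}$ in $\Omega$ with $\supp\chi_i\subset O_{x_i}$. Define
\[
a(x,z)=\sum_i\chi_i(x)a_{x_i}(z),\qquad Lu(x)=L_{a(x,\cdot)}u(x).
\]
Then $L\Phi<0$ and $L\Gamma<0$ in $\Omega$. If $a(x,z)<\frac12$, then $\sum_i\chi_i(x)\one_{\{a_{x_i}<1\}}(z)>\frac12$. By Chebyshev's inequality, this happens on at most a proportion $2\vartheta\le1-\mu$ of each $R_r$. The kernels $a(x,z)|z|^{-n-\sigma}$ therefore lie in one class $\cL$, and (i) follows.

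\medskip\noindent\emph{Step 4: comparison.}
Take $g\in C_c^\infty(B_{2^{-J}})$ with $0\le g\le1$ and $g(0)=1$. Suppose that $u$ is a continuous subsolution equal to $g$ in $\Omega^c$. For $\varepsilon>0$, the function $u-\Phi-\varepsilon\Gamma$ is upper semicontinuous. It equals $-\infty$ at the origin, and by \eqref{eq:Phi} it is nonpositive in $\Omega^c$. If it is positive somewhere, it has a global maximum at some $x\in\Omega$, and then
\[
Lu(x)\le L\Phi(x)+\varepsilon L\Gamma(x)<0 .
\]
We show, as in \cite[Lemma 3.3]{CS}, that this is impossible. By semiconcavity of $\Phi+\varepsilon\Gamma$ near $x$, there is $\varphi\in C^2_b$ with $\varphi\ge u+\zeta_x$ and $\varphi(x)=u(x)$. Glue $\varphi$, in shrinking neighbourhoods of $x$, to smooth uniform approximations of $u$ from above. This gives $\varphi_m\in C^2_b$ with $u\le\varphi_m\le\varphi$ and $\varphi_m\to u$ pointwise. We have $L\varphi_m(x)\ge0$, so $Lu(x)\ge0$ by Fatou's lemma.

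Hence $u\le\Phi+\varepsilon\Gamma$ for all $\varepsilon>0$, so $u\le\Phi$ outside the origin. By \eqref{eq:Phi} and continuity, $u(0)\le\frac12$. This contradicts $u(0)=g(0)=1$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^n$ be a bounded open set and let $0<\sigma<2$. The following are equivalent.
\begin{itemize}
\item[(a)] Problem \eqref{eq:D} has a viscosity solution for every admissible operator of order $\sigma$ and every bounded continuous $g$.
\item[(b)] Problem \eqref{eq:D} has a viscosity solution for every admissible linear operator $-L_{a(x,\cdot)}$, with $a$ bounded, smooth in $x$ and even in $z$, and every $g\in C_c^\infty(\R^n)$.
\item[(c)] Condition \eqref{eq:W} holds at every point of $\partial\Omega$.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (a) implies (b). By Theorem \ref{thm:nec}, (b) implies (c). If (c) holds, the set $S$ of Theorem \ref{thm:ex} is empty for every admissible operator, and (a) follows.
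\end{proof}

\begin{remark}
The operator in Theorem \ref{thm:nec} has kernels bounded by $C|z|^{-n-\sigma}$, and it satisfies the hypotheses of \cite{Mou} also for the larger class of test functions used there. The theorem also shows that there is no solution for the translation invariant operator $-M^-$ of the corresponding class $\cL$, since its subsolutions are subsolutions for $-L$.
\end{remark}

\begin{remark}
We give three examples.

(1) By \eqref{eq:h}, condition \eqref{eq:W} holds at $x_0$ if $\limsup_{r\to0}r^{-n}|B_r(x_0)\setminus\Omega|>0$. This includes the exterior cone condition.

(2) Let $n\ge2$, and suppose that near the origin $\Omega^c=\{x_n\ge0,\ |x'|\le x_n\phi(x_n)\}$, where $0\le\phi\le1$ is continuous and nondecreasing. For small $r$ we have $h_d(0,r)\ge c\,\phi(r/4)^{n-1}$, and $h_d(0,r)\le C\phi(r)^{d-1}$ if $d>1$. So \eqref{eq:W} holds at the tip if and only if $\int_0\phi(r)^p\,dr/r=\infty$ for every $p$. It holds for $\phi(r)=1/\log\log(1/r)$ and fails for $\phi(r)=1/\log(1/r)$.

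(3) Let $E\subset[0,1]$ be the Cantor set obtained by removing, at stage $k$, the middle fraction $1/(k+2)$ of each remaining interval. Then $|E|=0$. Let $\Omega=B\setminus E^n$, where $B$ is a ball containing $E^n$. By the mass distribution principle, $\inf_{r\le1}h_d(x,r)>0$ for all $x\in E^n$ and $d<n$. So $\Omega$ satisfies (c).
\end{remark}

\section{Nonuniqueness}

In this section the coefficient $a(x,z)$ is defined on $\R^n\times\R^n$, and $Lu(x)=L_{a(x,\cdot)}u(x)$. In particular $L_1$ is the operator with $a\equiv1$, so that $L_1e^{i\xi x_1}=-\gamma|\xi|^\sigma e^{i\xi x_1}$ for $\xi\in\R$, with $\gamma=\gamma(n,\sigma)>0$.

We construct a coefficient whose oscillations are grouped in blocks of scales. Homogenizing one block passes a sign on to the preceding, coarser block. There is no finest block, so both signs are consistent with the same operator.

\begin{lemma}\label{lem:non}
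Let $0<\delta<\frac12$ and $0<\varepsilon\le\frac14$. There are a bounded smooth function $f$ and a uniformly continuous $a:\R^n\times\R^n\to[1-\delta,1+\delta]$, radial in $z$, smooth for $z\ne0$ and with $a(x,0)=1$, for which the following holds. There exist continuous functions $u^\pm$ with $\|u^\pm\|\le\varepsilon$ such that, in the viscosity sense,
\[
Lu^++f\ge\tfrac14,\qquad Lu^-+f\le-\tfrac14\qquad\text{in }\R^n .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: two product measures.}
Let $\mathbb T=\R/2\pi\mathbb Z$ and $\delta_k=\delta/k$. Let $\nu_k^\pm$ be the probability measure on $\mathbb T$ with density proportional to $(1\pm\frac12\delta_k\cos y)^{-1}$. Then $\int\cos y\,d\nu_k^+<0$, and the shift $y\mapsto y+\pi$ interchanges $\nu_k^+$ and $\nu_k^-$.

Split the positive integers into consecutive finite blocks $J_1,J_2,\dots$. Let $\mathbb E^\pm$ denote expectation when the variables $y_1,y_2,\ldots\in\mathbb T$ are independent and $y_j$ has law $\nu_k^\pm$ for $j\in J_k$. By the law of large numbers, we can take each block so long that
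\[
\mathbb E^+\tanh\Big(-\sum_{j\in J_k}\cos y_j\Big)\ge\tfrac12 .
\]
A constant multiple $\chi_k$ of this hyperbolic tangent then satisfies $|\chi_k|\le1$ and $\mathbb E^\pm\chi_k=\pm\frac12$. Put
\[
c_0=\chi_1,\qquad c_j=\delta_k\,\chi_{k+1}\cos y_j\quad\text{for }j\in J_k .
\]
Each $c_j$ is a smooth function of finitely many variables. Let $c_{j,m}^\pm$ be its conditional expectation under $\mathbb E^\pm$ given $y_1,\dots,y_m$. Then $c_{0,0}^\pm=\pm\frac12$, and $c^\pm_{m,m}=\pm\frac12\delta_k\cos y_m$ for $m\in J_k$. Hence, for $m\ge1$,
\begin{equation}\label{eq:law}
\text{the law of $y_m$ under $\mathbb E^\pm$ has density proportional to }1/(1+c^\pm_{m,m}).
\end{equation}

\medskip\noindent\emph{Step 2: correctors.}
We shall choose positive integers $N_m$ and radial functions $\psi_m\in C_c^\infty(B_{1/m}\setminus\{0\})$, with $0\le\psi_m\le1$ and with disjoint supports. A function of the variables $y_j$ is then regarded as a function of $x$ by setting $y_j=N_jx_1$. Define
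\[
E_m^\pm[u]=L_1u+\sum_{j=1}^mc_{j,m}^\pm L_{\psi_j}u+c_{0,m}^\pm .
\]
This involves only the $N_j$ and $\psi_j$ with $j\le m$. Starting from $u_0^\pm=0$, we shall also construct smooth $2\pi$-periodic functions $u_m^\pm$ of $x_1$ such that
\begin{equation}\label{eq:ind}
\|u^\pm_m-u^\pm_{m-1}\|+\big\|E^\pm_m[u^\pm_m]-E^\pm_{m-1}[u^\pm_{m-1}]\big\|\le2^{-m}\varepsilon .
\end{equation}

Suppose this has been done up to $m-1$. We omit the sign $\pm$ from the notation. Consider
\[
H=\sum_{j=1}^{m-1}(c_{j,m}-c_{j,m-1})L_{\psi_j}u_{m-1}+c_{0,m}-c_{0,m-1},
\]
where we substitute $y_j=N_jx_1$ for $j<m$ and leave $y_m$ free. This is a smooth function of $(x_1,y_m)\in\mathbb T^2$, and its expectation in $y_m$ is zero. By \eqref{eq:law},
\[
\frac{H}{1+c_{m,m}}=\sum_{k\in\mathbb Z}\sum_{l\ne0}\alpha_{kl}\,e^{i(kx_1+ly_m)}
\]
with rapidly decreasing coefficients. For a positive integer $N$ put
\[
v_N(x)=\sum_{k\in\mathbb Z}\sum_{l\ne0}\frac{\alpha_{kl}}{\gamma|lN|^\sigma}\,e^{i(k+lN)x_1}.
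\]
This function is real, smooth and periodic, and $\|v_N\|\to0$ as $N\to\infty$. The ratio $|k+lN|/|lN|$ tends to $1$ and is at most $1+|k|$. Therefore, with $y_m=Nx_1$,
\begin{equation}\label{eq:cell}
\|H+(1+c_{m,m})L_1v_N\|\to0\qquad\text{as }N\to\infty .
\end{equation}
For $N_m=N$ and $u_m=u_{m-1}+v_N$ we have the identity
\begin{align*}
E_m[u_m]-E_{m-1}[u_{m-1}]={}&\big(H+(1+c_{m,m})L_1v_N\big)+\sum_{j=1}^{m-1}c_{j,m}L_{\psi_j}v_N\\
&+c_{m,m}L_{\psi_m}u_{m-1}-c_{m,m}L_{1-\psi_m}v_N .
\end{align*}

We make the four terms small by three successive choices. First take $\varrho<1/m$ such that $B_\varrho$ misses the supports of the earlier $\psi_j$ and $\varrho^{2-\sigma}\|D^2u_{m-1}\|$ is small. Then the third term is small whenever $\supp\psi_m\subset B_\varrho$.

Next take $N$ large. The first term is then small by \eqref{eq:cell}. The second term, and the part of the fourth coming from $|z|\ge\varrho/2$, are bounded by a fixed multiple of $\|v_N\|$, so they are small too.

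Finally take $\varrho'<\varrho/2$ such that $(\varrho')^{2-\sigma}\|D^2v_N\|$ is small, and let $\psi_m\in C_c^\infty(B_\varrho\setminus\{0\})$ equal $1$ for $\varrho'\le|z|\le\varrho/2$. This makes the rest of the fourth term small. The same $\varrho$, $N$ and $\psi_m$ can be used for both signs, and we obtain \eqref{eq:ind}.

\medskip\noindent\emph{Step 3: the limit.}
Define
\[
a(x,z)=1+\sum_{j=1}^\infty c_j(x)\psi_j(z),\qquad f=c_0 .
\]
The $\psi_j$ have disjoint supports shrinking to the origin, and $\|c_j\|\le\delta_k$ for $j\in J_k$. So the series converges uniformly, and $a$ has the stated properties. For each fixed $j$ we have $c^\pm_{j,m}=c_j$ once $m$ is large. Hence, for both signs, $1+\sum_{j=1}^mc_{j,m}^\pm\psi_j\to a$ uniformly. It follows that $E_m^\pm[\varphi]\to L\varphi+f$ locally uniformly for every $\varphi\in C^2_b$.

By \eqref{eq:ind}, $u_m^\pm$ converges uniformly to some $u^\pm$ with $\|u^\pm\|\le\varepsilon$. Since $E_0^\pm[0]=\pm\frac12$, we also have $\pm E_m^\pm[u_m^\pm]\ge\frac14$. Suppose that $u^+-\varphi$ has a global maximum at $x_0$, and let $\tau>0$. For large $m$, the function $u_m^+-\varphi-\tau\zeta_{x_0}$ has a global maximum at a point $x_m$, and $x_m\to x_0$. Thus
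\[
E_m^+[\varphi+\tau\zeta_{x_0}](x_m)\ge E_m^+[u_m^+](x_m)\ge\tfrac14 .
\]
Letting $m\to\infty$ and $\tau\to0$ gives $L\varphi(x_0)+f(x_0)\ge\frac14$. The argument for $u^-$ is symmetric.
\end{proof}

\begin{theorem}\label{thm:non}
Let $n\ge1$, $0<\sigma<2$ and $0<\delta<\frac12$. Let $\Omega$ be a ball, or any nonempty bounded open set satisfying \eqref{eq:W} at every boundary point. There are a bounded smooth $f$ and a uniformly continuous $a:\R^n\times\R^n\to[1-\delta,1+\delta]$, radial in $z$, such that the problem
\[
\begin{cases}
\displaystyle-\frac12\int_{\R^n}\big(u(x+z)+u(x-z)-2u(x)\big)\frac{a(x,z)}{|z|^{n+\sigma}}\,dz=f(x)&\text{in }\Omega,\\[6pt]
u=0&\text{in }\Omega^c
\end{cases}
\]
has at least two viscosity solutions.
\end{theorem}

\begin{proof}
Take $0\le\phi\in C_c^\infty(\Omega)$, not identically zero, so small that $\|\phi\|\le1$ and $\|L_{a'}\phi\|\le\frac14$ for every even function $0\le a'\le2$. Apply Lemma \ref{lem:non} with $\varepsilon=\|\phi\|/4$. The operator $I(x,r,\varphi)=-L\varphi(x)-f(x)$ is admissible. The function $u^++\phi-\varepsilon$ is a continuous subsolution of the problem, and $u^--\phi+\varepsilon$ is a continuous supersolution. By Theorem \ref{thm:ex}(ii) there are viscosity solutions $u_1$ and $u_2$ with
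\[
u_1\ge\phi-2\varepsilon,\qquad u_2\le-\phi+2\varepsilon .
\]
At a maximum point of $\phi$ we have $u_1>0>u_2$.
\end{proof}

\end{document}
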